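\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathtools,enumerate}
\usepackage[mathscr]{euscript}
\usepackage[margin=1.3in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\newtheorem{acorollary}[atheorem]{Corollary}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{definition*}{Definition}
\newtheorem{convention}[theorem]{Convention}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{remark*}{Remark}

\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\T}{\mathscr{T}}
\newcommand{\U}{\mathscr{U}}
\newcommand{\PP}{\mathscr{P}}
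\newcommand{\CC}{\mathscr{C}}
\newcommand{\KK}{\mathscr{K}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Mel}{\mathrm{Mel}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\var}{\mathrm{var}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\sh}{\mathrm{sh}}
\newcommand{\ho}{\mathbin{\widehat{\otimes}}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\ol}[1]{\overline{#1}}

\title{Correlators and Bogomolov's freeness conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We use multiple polylogarithms to prove freeness theorems for Galois groups. Bogomolov's conjecture predicts that a pro-$p$ absolute Galois group of a field containing all roots of unity has free commutator subgroup. It is the \'etale counterpart of Goncharov's freeness conjecture for mixed Tate motives. We prove it for all finitely generated groups, and we prove with no finiteness hypothesis that finitely generated subgroups of the commutator subgroup are free. We obtain the same results, in Positselski's formulation, for the maximal pro-$2$ Galois group of any field of odd characteristic.
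\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $p$ be a prime and let $F$ be a field containing a primitive $p$th root of unity. Its maximal Galois $p$-extension $F(p)$ contains the field $F_\infty$ generated by all $p$-power roots of all elements of $F$. We write
\[G \coloneqq \Gal(F(p)/F) \qquad \text{and} \qquad N \coloneqq \Gal(F(p)/F_\infty).\]
The quotient $G/N$ is described by Kummer theory, and if $F$ contains $\mu_{p^\infty}$ then $N$ is the commutator subgroup of $G$. This paper concerns the following prediction.

\begin{conjecture*}[Bogomolov, Positselski] The group $N$ is a free pro-$p$ group.
\end{conjecture*}

\subsection{Two freeness conjectures}

Kupers, Rudenko, and Sierra attach to any field a Lie coalgebra $\mathscr{G}(F)$ spanned by \emph{correlators}, a form of multiple polylogarithms. They conjecture that its comodules are the mixed Tate motives over $F$ and that its cohomology is rational algebraic $K$-theory \cite[Conjecture A]{KRS1}, and they prove this for number fields \cite{KRS2}. To get from there to Goncharov's polylogarithmic complexes one needs his freeness conjecture, according to which the quotient by the weight one part is cofree \cite{Gon95}, \cite[\S 10.2]{KRS1}. Together these make two predictions about the unipotent motivic Galois group of a field: it is detected by correlators, and its commutator subgroup is free.

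For a general field, the existence of that group rests on the Beilinson--Soul\'e conjecture. Its \'etale counterpart $G$ always exists, and its cohomology is Milnor $K$-theory modulo $p$ by the theorem of Rost and Voevodsky \cite{Voe}. For $G$ the second prediction is the conjecture above. It was made by Bogomolov for fields containing an algebraically closed field \cite{Bog}, see also \cite{BT}, and extended to all fields by Positselski \cite{Pos}.

Positselski proved it for local and global fields, and showed that it follows from a conjectural Koszul property of Milnor $K$-theory. Quadrelli and Weigel proved it when $G$ is of elementary type \cite{QW}. Thus for finitely generated $G$ it would follow from Efrat's elementary type conjecture \cite{Efr}. These arguments start from a description of the field, the group, or its cohomology. We know of no earlier result that applies without one.

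\subsection{Freeness of finitely generated pieces}

Our results hold for the following fields.

\begin{definition*} A field $F$ of characteristic different from $p$ is \emph{admissible} if
\begin{enumerate}[(i)]
\item $p$ is odd and the absolute Galois group of $F$ is a pro-$p$ group, or
\item $p=2$ and $F$ has odd characteristic, or
\item $p=2$ and, for some odd prime $\ell$, all polynomials $z^\ell-x$ with $x \in F$ split over $F$.
\end{enumerate}
\end{definition*}

\begin{atheorem}\label{thm:main} Let $F$ be admissible. For every finitely generated closed subgroup $H \subseteq G$, the intersection $H \cap N$ is a free pro-$p$ group. In particular:
\begin{enumerate}[(1)]
\item If $F^\times/p$ is finite, then the Bogomolov--Positselski conjecture holds for $F$.
\item Every finitely generated closed subgroup of $N$ is free.
\end{enumerate}
\end{atheorem}

Passing to fixed fields gives a statement about absolute Galois groups. It applies for instance to the Sylow subgroups for the function field of a complex variety.

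\begin{acorollary}\label{cor:sylow} Let $P$ be a closed pro-$p$ subgroup of the absolute Galois group of a field containing all roots of unity. Every finitely generated closed subgroup of $[P,P]$ is free. If $P$ is finitely generated, then $[P,P]$ is free.
\end{acorollary}

Freeness also constrains Milnor $K$-theory. The second part of the next result is the \'etale analogue of the description of $K$-theory by polylogarithmic complexes, with $F_\infty^\times/p$ in the role of the Bloch groups.

\begin{acorollary}\label{cor:milnor} Let $F$ be admissible, with $F^\times/p$ finite and nonzero, and with $\sqrt{-1} \in F$ if $p=2$.
\begin{enumerate}[(1)]
\item We have $\sum_{n \geq 0} (-1)^n \dim K^M_n(F)/p \leq 0$. In particular, if $K_3^M(F)/p=0$ then
\[\dim \mathrm{Br}(F)[p] < \dim F^\times/p.\]
\item If $F$ contains $\mu_{p^\infty}$, then for $n \geq 2$ there is an exact sequence
\[0 \lra H^{n-2}(G/N;F_\infty^\times/p) \lra {\textstyle\bigwedge^n}(F^\times/p) \lra K_n^M(F)/p \lra 0.\]
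\end{enumerate}
\end{acorollary}

\begin{remark*} Theorem \ref{thm:main} falls short of the full conjecture. We do not prove that $N$ is free when $G$ is infinitely generated, and for pro-$p$ groups this does not follow formally from (2). Remark \ref{rem:infinite} identifies the one step which uses finite generation.
\end{remark*}

\subsection{Correlators as functions on Galois groups}

The \'etale versions of correlators are the matrix coefficients of the action of $G$ on pro-$p$ paths in punctured lines. Our first step is to show that they detect $G$. The argument is in the spirit of Belyi and Anderson--Ihara \cite{Bel,AI}, and uses polynomials of small degree as Bass and Tate do \cite{BaT}.

\begin{atheorem}\label{thm:faithful} Suppose that $p=2$ or that the absolute Galois group of $F$ is a pro-$p$ group. Then $G$ acts faithfully on the collection of geometric pro-$p$ fundamental groupoids of the curves $\A^1 \setminus S$, with $S \subset F$ finite and with base points in $F$.
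\end{atheorem}

We then filter $N$ using a refinement of the depth filtration. Let $\Lambda = \Fp[[T]]$, and let $\T$ be the completed free associative $\Lambda$-algebra on letters $y_{x,k}$ with $x \in F^\times$ and $k \geq 0$. It is a Hopf algebra in which the letters are primitive. The following has no finiteness hypothesis.

\begin{atheorem}\label{thm:embedding} Let $F$ be admissible. For every closed subgroup $M \subseteq N$ there is a separated filtration of $\Fp[[M]]$ and an injective map of Hopf algebras
\[\Lambda \ho \gr\,\Fp[[M]] \lra \T.\]
\end{atheorem}

The coefficient of $T^n y_{x_1,0}\cdots y_{x_d,0}$ under this map is an \'etale version of the multiple polylogarithm $\mathrm{Li}_{n;1,\ldots,1}(x_1,\ldots,x_d)$ of \cite[\S 7.2.3]{KRS1}. Three properties of polylogarithms enter the proof, and we establish each in the form in which it is needed.
\begin{enumerate}[(1)]
\item Correlators are invariant under translation, so those of weight $d$ have depth less than $d$. As a result $N$ acts, to leading order, by concatenation of words (Section \ref{sec:symbol}).
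\item The quasi-shuffle relations show that these leading terms are primitive (Section \ref{sec:primitive}).
\item The distribution relations show that leading terms which are independent over $\Fp$ stay independent over $\Lambda$ (Section \ref{sec:proofs}).
\end{enumerate}
Over a field, graded Hopf subalgebras of free algebras are free by an argument of Milnor and Moore \cite[Theorem 4.4]{MM}. In Section \ref{sec:criterion} we adapt it to $\Lambda$, and Theorem \ref{thm:main} follows.

Several of these ideas have antecedents. Depth filtrations on Galois groups were studied by Goncharov \cite{Gon01}. The special role of polylogarithms with indices $1,\ldots,1$ after the first was found by Charlton, Radchenko, and Rudenko \cite{CRR}. Distribution relations are used to separate weights in depth two in \cite{CGRR}. Deriving quasi-shuffle relations from multiplicative convolution is an idea of Deligne and Terasoma \cite{DT}, and the Mellin transform we use is that of Gabber and Loeser \cite{GL}.

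\section{Paths in punctured lines}

In this section we recall the Galois action on fundamental groupoids and prove Theorem \ref{thm:faithful}.

\begin{convention} Passing to the perfect closure changes neither $G$ nor $N$, so we assume that $F$ is perfect. If $F$ is admissible, there is then a prime $\ell \neq p$ such that all $z^\ell-x$ with $x \in F$ split over $F$: take $\ell=2$ in case (i) and the characteristic in case (ii). We fix such an $\ell$. Subgroups and submodules are closed, maps are continuous, and generation is topological. Paths are composed from left to right.
\end{convention}

\subsection{Fundamental groupoids}

For a finite set $S \subset F$ and $a,b \in F$, let $\pi_S(a,b)$ be the set of pro-$p$ paths from $a$ to $b$ in $\A^1_{\ol F} \setminus S$. A point $a \in S$ stands for the tangential base point with coordinate $z-a$. Fix a generator $\tau$ of $\Z_p(1)$ and let $\chi$ be the cyclotomic character. We use the following standard facts \cite[XIII]{SGA1}, \cite[\S\S 10, 15]{Del}.

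\begin{enumerate}[(P1)]
\item For $s \in S$ there is a local monodromy loop $\tau_s \in \pi_S(s,s)$, and $g(\tau_s) = \tau_s^{\chi(g)}$. For any paths $\eta_s \in \pi_S(a,s)$, the group $\pi_S(a,a)$ is free pro-$p$ on the elements $\eta_s\tau_s\eta_s^{-1}$.
\item Let $\widetilde F^\times$ be the group of compatible systems of $p$-power roots of elements of $F^\times$. It is an extension of $F^\times$ by $\Z_p(1)$. For $s,s' \in F^\times$, the sets $\pi_{\{0\}}(0,s)$ and $\pi_{\{0\}}(s,s')$ are its fibres over $s$ and $s'/s$. Composition of paths is multiplication, and the Galois actions agree.
\item Let $f(z)$ be $z+c$, $cz$, or $z^\ell$, and let $S' \supseteq f^{-1}(S)$. There is a map of groupoids $f_* \colon \pi_{S'}(a,b) \to \pi_S(f(a),f(b))$. It sends $\tau_a$ to $\tau_{f(a)}^e$ if $f(a) \in S$, where $e$ is the multiplicity of $f$ at $a$, and to $1$ otherwise.
\end{enumerate}
The map in (P3) depends on lifts to $\widetilde F^\times$ of the leading coefficients of $f(z)-f(a)$ at the base points, where we always lift $1$ to $1$. Since $N$ fixes $\widetilde F^\times$, it commutes with $N$. If $0 \in S$, we say that a path \emph{lies over} its image in $\widetilde F^\times$.

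As $\chi \equiv 1$ modulo $p$, the absolute Galois group acts trivially on the Frattini quotient of $\pi_S(a,a)$. It therefore acts on all path spaces through a pro-$p$ group, that is, through $G$.

\subsection{Faithfulness}

\begin{proof}[Proof of Theorem \ref{thm:faithful}] If $F$ is finite then $F(p) = F(\mu_{p^\infty})$ and the result follows from (P2), so let $F$ be infinite. Say that $g \in G$ is \emph{trivial over} a finite subextension $E$ of $F(p)$ if it fixes $E$ and acts trivially on $\pi_S(a,b)$ for all finite $S \subset E$ and $a,b \in E \setminus S$. Every finite subextension lies in a tower of Kummer extensions of degree $p$. So it suffices to show that if $g$ is trivial over $E$, then it is trivial over $E(\theta)$, where $\theta \notin E$ and $\theta^p \in E$.

By (P2), $g$ fixes $\theta$. Let $a_1,\ldots,a_r \in E(\theta)$ be distinct. We must show that $g$ acts trivially on $\pi_{\{a_3,\ldots,a_r\}}(a_1,a_2)$, as loops are composites of such paths. Write $a_i = f_i(\theta)$ with $f_i \in E[z]$ of degree less than $p$. By our hypothesis on $F$, the differences $f_i-f_j$ split over $E$. Choose a finite $\mu_p$-stable set $S \subset E$ containing their roots and $0$, and choose $b \in E \setminus S$.

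The $p$th power map $\A^1 \setminus S \to \A^1 \setminus S^p$ is a Galois cover of degree $p$, so it induces an injection $\pi_S(b,\theta) \to \pi_{S^p}(b^p,\theta^p)$. Thus $g$ fixes every path from $b$ to $\theta$. As $z$ varies in $\A^1 \setminus S$ the points $f_i(z)$ remain distinct, so the sets
\[\pi_{\{f_3(z),\ldots,f_r(z)\}}(f_1(z),f_2(z))\]
are the fibres of a pro-\'etale cover of $\A^1_E \setminus S$ \cite[XIII]{SGA1}. Its monodromy is a pro-$p$ group, by the Frattini argument above. Transport along a path from $b$ to $\theta$ is therefore a $g$-equivariant bijection between the fibres at $b$ and $\theta$, and $g$ acts trivially on the first of these.
\end{proof}

\section{The depth filtration and the symbol}\label{sec:symbol}

In this section we define a filtration of $N$ and compute the leading term of its action on paths. From now on $F$ is admissible.

\subsection{Words and paths}

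Let $0 \in S$. Write $X = \tau_0-1$ and $X_s = \eta_s\tau_s\eta_s^{-1}-1$ for $s \in S \setminus \{0\}$, where $\eta_s \in \pi_S(0,s)$. Then $\Fp[[\pi_S(0,0)]]$ is the ring of noncommutative power series in $X$ and the $X_s$. Let $I$ be its augmentation ideal. Let $J$ be the ideal generated by the $X_s$, which is the kernel of the map to $\Fp[[\pi_{\{0\}}(0,0)]]$. We have
\begin{equation}\label{eqn:monomials}
J^d/J^{d+1} \cong \bigoplus_{s_1,\ldots,s_d} \Fp[[t_0,\ldots,t_d]], \qquad X^{k_0}X_{s_1}X^{k_1}\cdots X_{s_d}X^{k_d} \longleftrightarrow t_0^{k_0}\cdots t_d^{k_d}.
\end{equation}
Changing the paths $\eta_s$ multiplies each summand by a unit. For $s \in F^\times$ let $P_S(s) \coloneqq \Fp[[\pi_S(0,s)]]$. It is a $\Lambda$-module, with $T$ acting by left multiplication by $X$.

A word $w = y_{x_1,k_1}\cdots y_{x_d,k_d}$ has \emph{depth} $d$ and \emph{bidegree} $(d,k_1+\cdots+k_d)$. We order bidegrees lexicographically. Let $\T_d$, respectively $\T_{d,m}$, be the product of the modules $\Lambda w$ over all words of depth $d$, respectively bidegree $(d,m)$. Concatenation makes $\T$ a graded, or bigraded, algebra. We write $\langle t,w\rangle \in \Lambda$ for the coefficient of $w$ in $t$.

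Fix a lift $\tilde x \in \widetilde F^\times$ of each $x \in F^\times$, and put $\tilde w = \tilde x_1 \cdots \tilde x_d$. Given $\xi \in \widetilde F^\times$ over $s$, put $s_{d+1} = s$ and $s_i = s_{i+1}/x_i$. If $s_1,\ldots,s_d \in S$ we define
\begin{equation}\label{eqn:word-path}
[w;\xi] \coloneqq \eta\,(\tau_{s_1}-1)\,\epsilon_1 \cdots (\tau_{s_d}-1)\,\epsilon_d \in J^dP_S(s)/J^{d+1}P_S(s),
\end{equation}
where $\eta \in \pi_S(0,s_1)$ lies over $\xi\tilde w^{-1}$ and $\epsilon_i \in \Fp[[\pi_S(s_i,s_{i+1})]]$ lies over $\tilde x_i(\tau-1)^{k_i}$. Otherwise we put $[w;\xi]=0$. The class does not depend on the choice of $\eta$ and the $\epsilon_i$. In terms of \eqref{eqn:monomials} it is $t_1^{k_1}\cdots t_d^{k_d}$ times a unit that does not depend on the $k_i$. We thus get an isomorphism of $\Lambda$-modules
\begin{equation}\label{eqn:identification}
[-;\xi] \colon \T_d \overset{\cong}\lra \lim_S J^dP_S(s)/J^{d+1}P_S(s),
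\end{equation}
under which $\prod_{m' \geq m} \T_{d,m'}$ corresponds to the ideal $(t_1,\ldots,t_d)^m$ in each summand. Note that $t_0$ is not among the generators of this ideal.

\subsection{The symbol}

For $g \in N$ and a path $\eta$, put $c(g,\eta) \coloneqq g(\eta)\eta^{-1}-1$. We say that $g$ has \emph{depth at least $d$} if $c(g,\eta) \in J^d$ for all $S \ni 0$ and all paths $\eta$ from $0$ to a point of $F^\times$. By (P2), every $g \in N$ has depth at least $1$. If $g$ has depth at least $d$, then it fixes $X$ and it fixes each $X_s$ modulo $J^{d+1}$.

\begin{lemma}\label{lem:symbol} If $g$ has depth at least $d \geq 1$, there is a unique $\Psi(g) \in \T_d$ such that
\[g(\eta)-\eta \equiv [\Psi(g);\xi] \mod J^{d+1}P_S(s)\]
for all $S \ni 0$, all $s \in F^\times$, and all $\eta \in \pi_S(0,s)$, where $\eta$ lies over $\xi$.
\end{lemma}

\begin{proof} If $u$ is a loop at $0$ lying over $\tau^n$, then
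\[g(u\eta)-u\eta \equiv u\,(g(\eta)-\eta) \equiv (1+T)^n(g(\eta)-\eta),\]
and also $[w;\tau^n\xi] = (1+T)^n[w;\xi]$. So for fixed $s$, the isomorphism \eqref{eqn:identification} gives an element $\Psi(g)$ that is independent of $\eta$. It is independent of $s$ since the map $z \mapsto cz$ commutes with $g$ and takes $[w;\xi]$ to $[w;\tilde c\,\xi]$.
\end{proof}

\begin{definition} For $d \geq 1$, let $N^{d,m}$ consist of those $g$ of depth at least $d$ for which $\Psi(g)$ has no components of bidegree less than $(d,m)$. The \emph{symbol} $\psi(g) \in \T_{d,m}$ of such an element is the component of $\Psi(g)$ of bidegree $(d,m)$.
\end{definition}

The next result is the Galois-theoretic form of the statement that correlators of weight $d$ have depth less than $d$.

\begin{proposition}\label{prop:divisible} For $g \in N^{d,m}$, the symbol $\psi(g)$ is divisible by $T$. Equivalently, each $c(g,\eta)$ lies in $(t_0,t_1,\ldots,t_d)^{m+1}$ under \eqref{eqn:monomials}.
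\end{proposition}

\begin{proof} Let $\phi$ be the part of $c(g,\eta)$ of degree $d$ in the $X_s$ and of degree $m$ in $X$. We must show that $\phi=0$. By assumption there are no terms for which this pair of degrees is lexicographically smaller, and no monomial of $\phi$ starts with $X$.

Since $1+c(g,\eta)$ is group-like, $\phi$ is primitive for the coproduct in which $X$ and the $X_s$ are primitive. That is, it pairs to zero with shuffles of nonempty monomials. Suppose that $X$ occurs in $\phi$, and choose a monomial $vXu$ of $\phi$ with $v$ as short as possible. Then $v$ is nonempty and does not contain $X$. In every shuffle of $v$ and $Xu$ other than their concatenation, the first $X$ is preceded by fewer letters than $v$ has. So the coefficient of $vXu$ vanishes, a contradiction. Hence $X$ does not occur in $\phi$, which settles the case $m>0$.

Let $m=0$. Take any finite $S \subset F$, distinct $a,b \in S$, and $\eta \in \pi_S(a,b)$. Translating $a$ to $0$, we see that $c(g,\eta) \in I^d$ and that its class $\phi_{ab} \in I^d/I^{d+1}$ does not involve $X_a$. Here $I^d/I^{d+1}$ is, for every base point, canonically the space of noncommutative polynomials of degree $d$ in variables $X_s$ with $s \in S$. As $g$ fixes loops modulo $I^{d+1}$, the class $\phi_{ab}$ is independent of $\eta$. Putting $\phi_{aa}=0$, composition of paths gives
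\[\phi_{bc} = \phi_{ac}-\phi_{ab} \qquad \text{for all } a,b,c \in S.\]
So $\phi_{bc}$ involves none of the variables, and it vanishes because $d \geq 1$.
\end{proof}

\subsection{The action on paths from $0$ to $1$}

Let $\PP \coloneqq \lim_S P_S(1)$. Filter it by the powers of $J$, and refine this using \eqref{eqn:identification} with $\xi=1$. The result is a decreasing filtration indexed by bidegrees, with $\gr\,\PP = \T$.

\begin{proposition}\label{prop:action}\,
\begin{enumerate}[(i)]
\item For $g \in N^\nu$, the operator $g-1$ raises the filtration of $\PP$ by $\nu$ and induces left multiplication by $\psi(g)$ on $\T$.
\item The group $G$ preserves the filtration. It acts on $\T$ through $G/N$, by the ring automorphisms
\[\sigma(1+T) = (1+T)^{\chi(\sigma)}, \qquad \sigma(y_{x,k}) = (1+T)^{-\kappa_x(\sigma)}y_{x,k}, \qquad \text{where } \sigma(\tilde x) = \tau^{\kappa_x(\sigma)}\tilde x.\]
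\item The map $f(z) = z^\ell$ induces a filtered $N$-equivariant endomorphism $f_*$ of $\PP$. On $\T$ it fixes $1$ and is semilinear for the substitution $1+T \mapsto (1+T)^\ell$.
\end{enumerate}
\end{proposition}

\begin{proof} For (i), write $\nu = (d,m)$ and apply $g$ to \eqref{eqn:word-path}, for a word $w$ of depth $e$. As $g$ fixes the loops $\tau_s$, the difference $(g-1)[w;1]$ is modulo $J^{d+e+1}$ the sum of the terms in which either $\eta$ is replaced by $g(\eta)-\eta$, or one $\epsilon_i$ is replaced by $g(\epsilon_i)-\epsilon_i$. The first term is $[\Psi(g)w;1]$ by Lemma \ref{lem:symbol}. For the others, take $\epsilon_i = \alpha^{-1}X^{k_i}\beta$ with $\alpha$ and $\beta$ paths starting at $0$. Modulo $J^{d+1}$ we have
\[g(\epsilon_i)-\epsilon_i \equiv \alpha^{-1}\big(X^{k_i}c(g,\beta)-c(g,\alpha)X^{k_i}\big)\beta.\]
By Proposition \ref{prop:divisible}, every monomial in the bracket contains $X$ at least $k_i+m+1$ times. In \eqref{eqn:word-path} all of these stand to the right of $\tau_{s_1}-1$, so they all count towards the bidegree. These terms thus lie in strictly higher filtration than $\psi(g)w$.

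For (ii), the element $\sigma$ takes $\eta$ to a path over $\tau^{-\sum \kappa_{x_i}(\sigma)}\tilde w^{-1}$. It fixes $\tau_s-1$ modulo $(\tau_s-1)^2$, because $\chi(\sigma) \equiv 1$ modulo $p$. For the same reason it fixes $\tilde x(\tau-1)^k$ modulo $\tilde x(\tau-1)^{k+1}$.

For (iii), we take the limit of the maps $P_{f^{-1}(S)}(1) \to P_S(1)$ of (P3). They preserve $J$, and on each summand of \eqref{eqn:monomials} they are given, up to a unit, by the substitution $1+t_i \mapsto (1+t_i)^\ell$. They take paths over $1$ to paths over $1$.
\end{proof}

Conversely, if $g-1$ raises the filtration of $\PP$ by $\nu$ then $g \in N^\nu$, as one sees using the maps $z \mapsto cz$. So the $N^\nu$ are closed normal subgroups of $G$, and they satisfy
\begin{equation}\label{eqn:p-series}
[N^\mu,N^\nu] \subseteq N^{\mu+\nu}, \qquad (N^\nu)^p \subseteq N^{p\nu}, \qquad \bigcap_m N^{d,m} = N^{d+1,0}, \qquad \bigcap_\nu N^\nu = 1.
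\end{equation}
The last equality is Theorem \ref{thm:faithful}. Moreover, $\psi$ induces an injective homomorphism $N^{d,m}/N^{d,m+1} \to \T_{d,m}$.

\section{Symbols are primitive}\label{sec:primitive}

In this section we prove the quasi-shuffle relations, in the following form. Write $\sh(u,v)$ for the sum of all shuffles of two words $u$ and $v$.

\begin{proposition}\label{prop:primitive} For $g \in N^\nu$, the symbol $\psi(g)$ is primitive. That is, $\langle\psi(g),\sh(u,v)\rangle = 0$ for all nonempty words $u$ and $v$.
\end{proposition}

We use perverse sheaves on a curve and their vanishing cycles \cite{BBD}, \cite[XIII]{SGA7}, with coefficients in $\Fp$ or in $\mathbb{K} \coloneqq \Fp((T))$ \cite{Eke}. To match our convention for paths, maps between fibres are written on the right.

\subsection{Vanishing cycles and convolution}

Let $\CC$ be the category of perverse $\Fp$-sheaves on $\mathbb{G}_{m,\ol F}$ whose composition factors are the constant sheaf $\Fp[1]$ and skyscrapers $\delta_x$ with $x \in F^\times$. Call an object \emph{negligible} if all its factors are constant, and let $\ol\CC$ be the quotient of $\CC$ by the negligible objects.

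Given $Q \in \CC$, choose $S \ni 0$ such that $Q$ is a shifted local system on $\A^1 \setminus S$. This local system is unipotent, and we write $Q_a$ for its fibre at a base point $a$. For $s \in S \setminus \{0\}$ we have the vanishing cycles and the maps
\[Q_s \xrightarrow{\can} \Phi_s(Q) \xrightarrow{\var} Q_s,\]
whose composite is $\tau_s-1$. The functor $\Phi = \bigoplus_s \Phi_s$ is exact and kills negligible objects, so it is defined on $\ol\CC$. An element $\epsilon \in \Fp[[\pi_S(s,s')]]$ gives a natural operator
\[\{\epsilon\} \colon \Phi_s(Q) \xrightarrow{\var} Q_s \overset{\epsilon}\lra Q_{s'} \xrightarrow{\can} \Phi_{s'}(Q), \qquad \text{and} \qquad \{\epsilon(\tau_{s'}-1)\epsilon'\} = \{\epsilon\}\{\epsilon'\}.\]

A \emph{good filtration} of $Q$ is a finite filtration $Q = Q^0 \supseteq Q^1 \supseteq \cdots$ in $\ol\CC$ whose graded pieces are sums of skyscrapers. The operators $\{\epsilon\}$ vanish on skyscrapers, so they raise a good filtration by one. By the displayed identity, the operator induced on $\gr\,\Phi(Q)$ depends only on the image of $\epsilon$ in $\Fp[[\pi_{\{0\}}(s,s')]]$. We let the letter $y_{x,k}$ act on $\gr\,\Phi(Q)$ by the sum over $s$ of the operators $\gr^i\Phi_s \to \gr^{i+1}\Phi_{sx}$ given by $\tilde x(\tau-1)^k$. This right action of words commutes with filtered maps and with translations of $\Gm$.

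The convolution of two objects is $Q * Q' \coloneqq {}^{\mathrm p}\mathscr{H}^0 R\mathrm{mult}_!(Q \boxtimes Q')$.

\begin{lemma}\label{lem:convolution} Good filtrations of $Q$ and $Q'$ induce a good filtration of $Q * Q'$, and there is an isomorphism
\[\gr\,\Phi(Q*Q') \cong \gr\,\Phi(Q) \otimes \gr\,\Phi(Q')\]
under which $\Phi_s \otimes \Phi_{s'}$ lies in $\Phi_{ss'}$ and each letter $y$ acts as $y \otimes 1+1 \otimes y$.
\end{lemma}

\begin{proof} Convolving with $\delta_x$ is translation by $x$, and the derived convolution of two constant sheaves has constant cohomology sheaves. By d\'evissage, $Q*Q'$ lies in $\CC$, it is negligible if $Q$ or $Q'$ is, and the other perverse cohomology sheaves are always negligible. So $*$ induces a functor on $\ol\CC$ that is exact in each variable. The filtration by the subobjects $\sum_{i+j=n} Q^i * Q'^j$ then has graded pieces $\bigoplus_{i+j=n} \gr^i Q * \gr^j Q'$. These are sums of skyscrapers, and we get the isomorphism.

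An element of $\gr^i \otimes \gr^j$ comes from $Q^i * Q'^j$, so $y$ maps it into $(\gr^{i+1} \otimes \gr^j) \oplus (\gr^i \otimes \gr^{j+1})$. The first component can be computed in the quotient $Q^i * \gr^j Q'$. This is a sum of translates of $Q^i$, so the component is $y \otimes 1$. The second component is $1 \otimes y$ by symmetry.
\end{proof}

\subsection{The Mellin transform}

The tower of $p^n$th power maps defines a rank one local system $\KK$ of $\mathbb{K}$-vector spaces on $\mathbb{G}_{m,F_\infty}$, on which $\tau_0$ acts by $(1+T)^{-1}$. It satisfies $\mathrm{mult}^*\KK \cong \KK \boxtimes \KK$. Its fibre at the tangential base point $0$ has a canonical basis vector, and the transport of this vector along any path to a point of $F^\times$ is fixed by $N$.

The geometric cohomology of $\KK$ vanishes, with or without compact supports. By d\'evissage, for $Q \in \CC$ the cohomology of $Q \otimes \KK$ agrees with its compactly supported cohomology and is concentrated in degree zero. We call it the \emph{Mellin transform} $\Mel(Q)$. This is an exact functor that kills negligible objects, and the K\"unneth formula gives
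\begin{equation}\label{eqn:kunneth}
\Mel(Q*Q') \cong \Mel(Q) \otimes_{\mathbb{K}} \Mel(Q').
\end{equation}
This isomorphism is Galois equivariant if $Q$ and $Q'$ are defined over $F_\infty$.

\begin{lemma}\label{lem:mellin} For $\alpha \in P_S(s)$ with $s \in S \setminus \{0\}$ there are natural maps $\iota_\alpha \colon \Mel(Q) \to \Phi_s(Q) \otimes \mathbb{K}$ with the following properties.
\begin{enumerate}[(i)]
\item The map $\alpha \mapsto \iota_\alpha$ is continuous and $\Lambda$-linear, and $\iota_{\alpha(\tau_s-1)\epsilon} = \iota_\alpha\{\epsilon\}$.
\item For any paths $\eta_s \in \pi_S(0,s)$, the map $(\iota_{\eta_s})_s \colon \Mel(Q) \to \Phi(Q) \otimes \mathbb{K}$ is an isomorphism.
\item If $Q$ is defined over $F_\infty$, then $g(e\,\iota_\alpha) = (ge)\,\iota_{g\alpha}$ for $g \in \Gal(\ol F/F_\infty)$ and $e \in \Mel(Q)$.
\end{enumerate}
\end{lemma}

\begin{proof} Let $\widehat Q$ be the cone of the adjunction map from the constant sheaf $\Mel(Q)$ to $Q \otimes \KK$. It is an extension of perverse sheaves
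\[0 \lra Q \otimes \KK \lra \widehat Q \lra \Mel(Q)[1] \lra 0.\]
It is functorial in $Q$, as there are no nonzero maps from a constant perverse sheaf to $Q \otimes \KK$. It has the same vanishing cycles as $Q \otimes \KK$. Its monodromy group is a compact group of triangular matrices with diagonal entries in $1+T\Lambda$, so it is a pro-$p$ group.

Since $\tau_0-1$ is invertible on $(Q \otimes \KK)_0$, each $e \in \Mel(Q)$ has a unique $\tau_0$-invariant lift $\hat e \in \widehat Q_0$. For a path $\eta$, we define $e\,\iota_\eta$ by transporting $\hat e$ along $\eta$, applying $\can$ to get an element of $\Phi_s(Q) \otimes \KK_s$, and trivialising $\KK_s$ by transport along $\eta$. We extend this by linearity and continuity.

Replacing $\eta$ by $\tau_0\eta$ changes only the trivialisation, so $\iota_{\tau_0\eta} = (1+T)\iota_\eta$. For a path $\epsilon$ starting at $s$, the paths $\eta\tau_s\epsilon$ and $\eta\epsilon$ give the same trivialisation. On $\widehat Q_s$ the operator $\tau_s-1$ is $\can$ followed by $\var$, and $\var$ lands in $(Q \otimes \KK)_s$ by naturality. This gives (i). Part (iii) holds by transport of structure, because $g$ fixes the trivialisations.

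Both functors in (ii) are exact, so it suffices to check it on simple objects. Both vanish on $\Fp[1]$. For $Q = \delta_x$, the sheaf $\widehat Q$ is the extension by zero of a constant sheaf on $\Gm \setminus \{x\}$, and for this $\can$ is an isomorphism.
\end{proof}

\subsection{Proof of Proposition \ref{prop:primitive}}

Let $g \in N^{d,m}$, and lift it to $\Gal(\ol F/F_\infty)$. We may assume that $uv$ has bidegree $(d,m)$. Then $u$ and $v$ have depth less than $d$.

\medskip\noindent\emph{Step 1: a sheaf that detects $u$ and $v$.} Let $S$ contain $0$, $1$, and the partial products $x_1\cdots x_i$ of both $u$ and $v$. Let $n>d+m$, and let $\LL$ be the local system on $\A^1_F \setminus S$ with fibres $P_S(s)/(J^d+I^n)P_S(s)$. Put $Q = j_!\LL[1]$, where $j$ is the inclusion into $\Gm$. For this sheaf $\can$ identifies $\Phi_s(Q)$ with $\LL_s$, and then $\var = \tau_s-1$.

The powers of $J$ filter $Q$, with $Q^d=0$. Each $\gr^i\LL$ extends to a unipotent local system on $\Gm$, so $j_!\gr^i\LL[1]$ is an extension of a negligible object by a sum of skyscrapers. The filtration is thus good.

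Let $q \in \gr^0\Phi_1(Q)$ be the class of a path over $1 \in \widetilde F^\times$. If the partial products of a word $w$ lie in $S$, then $q \cdot w$ is the class of $[w;\tilde w]$, and otherwise $q \cdot w = 0$. The nonzero elements among these are linearly independent, and they include $q \cdot u$ and $q \cdot v$. So there is a functional $\lambda_u$ with $\lambda_u(q \cdot w) = \delta_{u,w}$ for all $w$, and similarly a functional $\lambda_v$. By Lemma \ref{lem:convolution},
\begin{equation}\label{eqn:multiplicity}
(\lambda_u \otimes \lambda_v)\big((q \otimes q) \cdot w\big) = \text{the multiplicity of $w$ in $\sh(u,v)$}.
\end{equation}

\medskip\noindent\emph{Step 2: $g$ acts trivially on $\Mel(Q*Q)$.} Since $g$ has depth at least $d$, it acts trivially on $\Phi(Q)$. By Lemma \ref{lem:mellin}(i) and $Q^d=0$, we have $\iota_{g\eta} = \iota_\eta$ on $\Mel(Q)$. By parts (ii) and (iii) of that lemma, $g$ acts trivially on $\Mel(Q)$. Now apply \eqref{eqn:kunneth}.

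\medskip\noindent\emph{Step 3: the action on $\Phi(Q*Q)$.} We now apply Lemma \ref{lem:mellin} to $Q*Q$, using a larger set of punctures. Lift $q \otimes q$ to $z \in \Phi_1(Q*Q)$. By Lemma \ref{lem:mellin}(ii), with $\eta_1$ lying over $1$, there is an $e \in \Mel(Q*Q)$ with $e\,\iota_{\eta_1} = z$ and $e\,\iota_{\eta_s}=0$ for $s \neq 1$.

Let $\xi = \tilde u\tilde v$ lie over $s$. Choose $r \in \Z_p$ so that $\eta = \tau_0^r\eta_s$ lies over $\xi$. By Step 2 and Lemma \ref{lem:mellin}(iii),
\[(g-1)(e\,\iota_\eta) = e\,\iota_{g\eta-\eta}.\]
The left side is $0$ or $(1+T)^r(g-1)z$. In both cases it is $(1+T)^r$ times a vector with coefficients in $\Fp$. By Lemmas \ref{lem:symbol} and \ref{lem:mellin}(i), the right side lies in filtration $d$, and its class in $\gr^d$ is
\[\sum_w \langle\Psi(g),w\rangle\,(e\,\iota_{\eta_w}) \cdot w, \qquad \text{where $\eta_w$ lies over $\xi\tilde w^{-1}$.}\]
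The class of $e\,\iota_{\eta_w}$ in $\gr^0$ is a multiple of $q \otimes q$. It equals $q \otimes q$ if $\tilde w = \xi$, which is the case for every shuffle of $u$ and $v$. Applying $\lambda_u \otimes \lambda_v$ and using \eqref{eqn:multiplicity}, we find
\[\langle\psi(g),\sh(u,v)\rangle \in (1+T)^r\,\Fp.\]
This element is divisible by $T$ by Proposition \ref{prop:divisible}, so it vanishes. \qed

\section{A freeness criterion}\label{sec:criterion}

In this section we show that suitable Hopf subalgebras of $\T$ are free up to $T$-torsion. We grade $\T$ by depth only. Modules are graded and compact in each degree, and tensor products are completed and taken over $\Lambda$. A torsion-free compact $\Lambda$-module is a product of copies of $\Lambda$, so it is projective and flat; see \cite[Chapter 5]{RZ} for generalities on compact modules.

Let $\Gamma \subseteq G/N$ be a subgroup that is a $p$-adic Lie group. By Proposition \ref{prop:action}(ii) it acts on $\T$ by semilinear Hopf algebra automorphisms, and it preserves the line spanned by each word. This makes $\T$ a module over
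\[\Omega \coloneqq \Fp[[\Z_p(1) \rtimes \Gamma]] \supseteq \Lambda,\]
a noetherian ring \cite[V.2.2.4]{Laz65}. In any $\Omega$-module the kernels of the powers of $T$ are submodules. Hence the $T$-torsion of a finitely generated $\Omega$-module is killed by a single power of $T$.

Let $\U \subseteq \T$ be a $\Gamma$-stable graded Hopf $\Lambda$-subalgebra, with positive part $\U^+$. For a left $\U$-module $B$, let $H_*(\U;B)$ be the homology of the completed bar complex $(\U^+)^{\ho *} \ho B$, and put $\ol B \coloneqq B/\U^+B$.

\begin{proposition}\label{prop:criterion} If $\U^+/(\U^+)^2$ is finitely generated over $\Omega$, then each graded piece of $H_2(\U;\Lambda)$ is killed by a power of $T$.
\end{proposition}

\subsection{Small and pure submodules}

Let $\mathscr{X}$ be either $\T$ or $\T^+$. A submodule $B \subseteq \mathscr{X}$ is \emph{small} if it is generated, as a $\Gamma$-stable $\U$-module, by finitely many homogeneous elements. Then $\ol B$ is finitely generated over $\Omega$. A small submodule $B$ is \emph{pure} if $\ol B \to \ol{B'}$ is injective for all small $B' \supseteq B$.

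\begin{lemma}\label{lem:pure} Every small submodule is contained in a pure one.
\end{lemma}

\begin{proof} A small module $B$ is pure in large degrees, since $\ol B$ vanishes there. Suppose it is pure in degrees greater than $j$. Sums of small modules are small and $\Omega$ is noetherian, so there is a small $B' \supseteq B$ for which the kernel of $\ol B_j \to \ol{B'}_j$ contains all other such kernels. Let $B''$ be obtained from $B$ by adding the generators of $B'$ of degree less than $j$.

The map $\ol B \to \ol{B''}$ is surjective in degrees at least $j$. In degree $j$ it has the same kernel as $\ol B \to \ol{B'}$, because $(\U^+B'')_j = (\U^+B')_j$. So $B''$ is pure in degrees at least $j$, and we conclude by descending induction.
\end{proof}

\begin{lemma}\label{lem:almost-free} If $B$ is pure and $i>0$, then each graded piece of $H_i(\U;B)$ is killed by a power of $T$.
\end{lemma}

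\begin{proof} The torsion of $\ol B$ is killed by some $T^c$. The quotient by it is projective over $\Lambda$, so lifts isomorphically to a graded $\Lambda$-submodule $W \subseteq B$. By induction on $j$, the cokernel of the multiplication map $\U \ho W \to B$ is killed by $T^{c(j+1)}$ in degree $j$. It remains to prove that this map is injective.

For a word $w$, put $\partial_w \coloneqq (\langle-,w\rangle \otimes \id) \circ \Delta \colon \T \to \T$. On $\T^+ = \prod_y \T y$, we instead define $\partial_w(\sum t_yy) \coloneqq \sum \partial_w(t_y)y$. In both cases
\[\partial_w(ub) = \sum_{w = w'w''} \partial_{w'}(u)\,\partial_{w''}(b) \qquad \text{for $u \in \U$ and $b \in \mathscr{X}$},\]
and $\partial_{w'}(u) \in \U$ because $\U$ is a Hopf subalgebra. Each $\partial_w$ commutes with each element of $\Gamma$ up to a unit of $\Lambda$. It follows that $\partial_wB$ is contained in a small module.

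Suppose that $z = \sum_i z_i$, with $z_i \in \U_i \ho W_{n-i}$, is a nonzero element of the kernel, and let $i$ be least with $z_i \neq 0$. Let $w$ be a word of depth $i$. Choose a small $B' \supseteq B$ that contains $\partial_{w''}B$ for all final segments $w''$ of $w$. For $b \in B$, the element $\partial_w(ub)$ is congruent modulo $\U^+B'$ to $\langle u,w\rangle b$ if $u$ has degree $i$, and to $0$ if $u$ has larger degree. So $(\langle-,w\rangle \otimes \id)(z_i) \in W$ vanishes in $\ol{B'}$, and hence it vanishes by purity. As $w$ was arbitrary, $z_i$ maps to zero in $\T_i \ho W = \prod_w W$. Since $W$ is flat we get $z_i=0$, a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{prop:criterion}}

By hypothesis $\U^+ \subseteq \T^+$ is small. Using Lemma \ref{lem:pure}, choose a pure submodule $B$ of $\T^+$ containing $\U^+$, and then a pure submodule $C$ of $\T$ containing $\U+B$. The inclusion $\U \subseteq C$ is compatible with the augmentations to $\Lambda$. So the connecting homomorphism of $0 \to C^+ \to C \to \Lambda \to 0$ factors as
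\[H_2(\U;\Lambda) \lra H_1(\U;\U^+) \lra H_1(\U;B) \lra H_1(\U;C^+).\]
Its kernel is a quotient of $H_2(\U;C)$, and its image is a subquotient of $H_1(\U;B)$. Now apply Lemma \ref{lem:almost-free} to $B$ and $C$. \qed

\section{Freeness of Galois groups}\label{sec:proofs}

In this section we prove Theorems \ref{thm:embedding} and \ref{thm:main}, and deduce the corollaries.

\subsection{The graded group algebra}

Let $M \subseteq N$ be a subgroup. Put $M^\nu = M \cap N^\nu$ and $R = \Fp[[M]]$. Let $R^\nu$ be the closed span of the products $(g_1-1)\cdots(g_r-1)$ with $g_i \in M^{\nu_i}$ and $\sum \nu_i \geq \nu$. We call a filtration indexed by bidegrees \emph{continuous} if it satisfies the last two conditions of \eqref{eqn:p-series}.

\begin{lemma}\label{lem:jennings} The filtrations of $R$ and of its completed tensor powers are continuous, and taking associated gradeds commutes with these tensor powers. The Hopf algebra $\gr\,R$ is generated by its primitive elements, and these are given by $\gr\,M$.
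\end{lemma}

\begin{proof} Cofiltered limits of compact modules are exact, so it suffices to prove this for the finite quotients $\ol M$ of $M$. By \eqref{eqn:p-series} and compactness, the image filtration on $\ol M$ is continuous. It has finitely many jumps and the augmentation ideal of $\Fp[\ol M]$ is nilpotent, which gives the first sentence.

We may then reindex by $(d,m) \mapsto Cd+m$ with $C$ large. As usual $\gr\,\ol M$ is a restricted Lie algebra, and its restricted enveloping algebra surjects onto $\gr\,\Fp[\ol M]$ \cite{Laz54,Qui}. Both have dimension $|\ol M|$, so they are isomorphic. The second sentence follows from \cite[Theorem 6.11]{MM}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:embedding}] By Proposition \ref{prop:action}(i), the algebra $\gr\,R$ acts on $\T$ by left multiplications. So $r \mapsto r \cdot 1$ is an algebra map $\gr\,R \to \T$, given by $\psi$ on $\gr\,M$. It is a map of coalgebras by Proposition \ref{prop:primitive}. Let $U$ be its image.

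We claim that $\Lambda \ho_{\Fp} U \to \T$ is injective. By Proposition \ref{prop:action}(iii), $f_*$ fixes $U$ pointwise. Suppose that $\sum_n T^nu_n = 0$ with $u_n \in U_\nu$. Applying $f_*^j$ gives
\[\sum_n \big((1+T)^{\ell^j}-1\big)^n u_n = 0 \qquad \text{for all } j \geq 0.\]
So for each word $w$, the series $\sum_n Z^n\langle u_n,w\rangle \in \Fp[[Z,T]]$ is divisible by the infinitely many distinct primes $1+Z-(1+T)^{\ell^j}$. It therefore vanishes, and all $u_n$ are zero.

By the claim and flatness, $U \ho_{\Fp} U \to \T \ho_\Lambda \T$ is injective. A nonzero element of least depth in the kernel of $\gr\,R \to U$ would thus be primitive. But $\psi$ is injective on $\gr\,M$, so $\gr\,R \cong U$ by Lemma \ref{lem:jennings}. The claim now gives the theorem.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Put $M = H \cap N$ and $\Gamma = H/M \subseteq G/N$. By Kummer theory the kernel of $\chi$ on $\Gamma$ is abelian, and $\Gamma$ acts on it through $\chi$. As $\Gamma$ is finitely generated, it is a $p$-adic Lie group. The five-term exact sequence shows that the $\Gamma$-coinvariants of $H_1(M;\Fp)$ are finite. By Nakayama's lemma, $H_1(M;\Fp)$ is finitely generated over the noetherian ring $\Fp[[\Gamma]]$.

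To prove that $M$ is free, we must show that $H_2(M;\Fp)=0$ \cite[Theorem 7.7.4]{RZ}. Let $C$ be the reduced completed bar complex of $R$, concentrated in degrees at least $1$, which computes the homology of $M$. By Lemma \ref{lem:jennings} it has a continuous $H$-invariant filtration $C^\nu$, whose associated graded is the bar complex of $\gr\,R$. Bidegrees are well-ordered, and homology commutes with cofiltered limits of compact complexes. So it suffices to prove that $H_2(\gr^\nu C) = 0$, assuming this for all smaller bidegrees.

For $\mu \leq \nu$, the assumption gives $H_2(C/C^\mu)=0$. Thus $H_1(C^\mu)$ injects into $H_1(M;\Fp)$. It also surjects onto $H_1(\gr^\mu C)$, the module of indecomposables of $\gr\,R$ in bidegree $\mu$. This module is therefore finitely generated over $\Fp[[\Gamma]]$.

Let $U' \subseteq \gr\,R$ be the subalgebra generated by the finitely many pieces whose bidegree is at most $\nu$ in both coordinates. It is a $\Gamma$-stable Hopf subalgebra that agrees with $\gr\,R$ in those bidegrees, and its indecomposables are finitely generated over $\Fp[[\Gamma]]$. The map of Theorem \ref{thm:embedding} is $\Gamma$-equivariant, because $G$ fixes $1 \in \T$. So $\U \coloneqq \Lambda \ho_{\Fp} U'$ satisfies the hypothesis of Proposition \ref{prop:criterion}. In bidegree $\nu$ we have
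\[H_2(\U;\Lambda)_\nu \cong \Lambda \ho_{\Fp} H_2(\gr^\nu C).\]
The left side is killed by a power of $T$ and the right side is torsion-free, so $H_2(\gr^\nu C)=0$.

This proves that $H \cap N$ is free. For (1) take $H=G$, which is finitely generated exactly when $F^\times/p$ is finite. For (2) take $H \subseteq N$. \qed

\begin{remark}\label{rem:infinite} Finite generation serves only to bound $T$-torsion in Section \ref{sec:criterion}. Theorem \ref{thm:embedding} alone gives no such bound: evaluating power series at the points $(1+T)^{\ell^j}-1$ is injective, but the cokernel has torsion of unbounded order.
\end{remark}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:sylow}] In characteristic $p$ the group $P$ is itself free, by Artin--Schreier theory, and so are its subgroups. Otherwise let $F$ be the fixed field of $P$. It is admissible, with $\ell=3$ if $p=2$ and the characteristic is zero. We have $G=P$ and $N=[P,P]$, so Theorem \ref{thm:main} applies.
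\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:milnor}] By the norm residue theorem \cite{Voe}, the ring $H^*(G;\Fp) \cong K^M_*(F)/p$ is a quotient of the exterior algebra on $F^\times/p$, and $K^M_2(F)/p \cong \mathrm{Br}(F)[p]$. In particular, the minimal free resolution of $\Fp$ over $\Fp[[G]]$ is finite, with ranks $\dim K_n^M(F)/p$. Put $\Gamma = G/N$. Taking $N$-coinvariants gives a complex of free $\Fp[[\Gamma]]$-modules with the same ranks, whose homology is $H_*(N;\Fp)$.

The group $\Gamma$ is a semidirect product of some $\Z_p^r$ with $\chi(G) \subseteq 1+2p\Z_p$. It is a nontrivial uniform group, so $\Fp[[\Gamma]]$ is a noetherian domain \cite{Laz65} over which $\Fp$ has rank zero. By Theorem \ref{thm:main}, $H_i(N;\Fp)=0$ for $i \geq 2$. Hence
\[\sum_{n \geq 0} (-1)^n \dim K^M_n(F)/p = -\operatorname{rank} H_1(N;\Fp) \leq 0,\]
which proves (1).

For (2), the Hochschild--Serre spectral sequence has only two rows, and $H^1(N;\Fp) \cong F_\infty^\times/p$. This gives a long exact sequence
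\[\cdots \lra H^{n-1}(G;\Fp) \lra H^{n-2}(\Gamma;F_\infty^\times/p) \lra H^n(\Gamma;\Fp) \lra H^n(G;\Fp) \lra \cdots.\]
If $\mu_{p^\infty} \subset F$ then $H^n(\Gamma;\Fp) \cong \bigwedge^n(F^\times/p)$. It surjects onto $H^n(G;\Fp)$ for every $n$, so the sequence breaks up as claimed.
\end{proof}

\end{document}
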